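# The isomorphism problem for integral group rings of locally nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The isomorphism problem for a group $G$ asks whether $\mathbb ZG\cong\mathbb ZH$ forces $G\cong H$. We answer it affirmatively for all countable nilpotent groups and, more generally, for all countable locally nilpotent groups, with no restriction on their torsion. For a locally nilpotent group of arbitrary cardinality we show that $G$ and $H$ are joined by a back-and-forth system of partial isomorphisms. The proof extends Weiss's rigidity theorem to groups of units which are finite only modulo the center, and removes the resulting central factors by a natural retraction.

## 1. Introduction: The isomorphism problem

We prove here that every countable locally nilpotent group is determined up to isomorphism by its integral group ring (Theorem 7, §8).

The question whether $\mathbb ZG$ determines $G$ goes back to Higman [Hi]. Roggenkamp and Scott settled it for finite nilpotent groups [RS]. Weiss then showed that, for a finite $p$-group $P$, every finite group of normalized units of $\mathbb Z_pP$ is conjugate to a subgroup of $P$ [W]. For finite groups in general the answer is negative, by Hertweck's example [He]. Infinite groups bring obstructions of their own. Mazur observed that a failure of the normalizer property in a finite group can produce a counterexample after adjoining a single infinite cyclic factor [M].

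The problem for infinite nilpotent groups has a long history, cf. [S]. Röhl showed that $H$ is nilpotent whenever $G$ is; for this and for some special classes of groups see Furukawa [F]. Work of Ritter and Sehgal [RiS] and of Jespers and Juriaans [JJ] settles the case of finitely generated groups of class two. The latter authors also showed that the class of a finitely generated nilpotent group without $2$-torsion is determined by its group ring, a partial answer to a question of Sehgal.

Our main concern is with groups whose torsion subgroup is infinite. For these the equality $\mathbb ZG=\mathbb ZH$ gives no evident way to match the group ring of a finitely generated subgroup of $G$ with that of a subgroup of $H$. We therefore work with embeddings. To sufficiently many finitely generated subgroups of $H$ we attach embeddings into $G$ which, up to conjugacy, are compatible with restriction and inversion. The isomorphism is then assembled by going back and forth, much as in Elliott's classification of limits of semisimple algebras [E].

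The embeddings are constructed one prime at a time. The essential step is Theorem 2. There we apply Weiss's theorem on permutation lattices to an endomorphism ring, on which the troublesome central units act trivially. We use that theorem in the generality given by MacQuarrie, Symonds and Zalesskii [MSZ]. The other borrowed ingredients are Coleman's fixed point argument [C], Green's indecomposability theorem [Gr], the integral logarithm of Oliver and Taylor (cf. [O]), and the computation of $K_1$ of a skew Laurent ring by Farrell and Hsiang [FH].

Throughout, $V(RG)$ is the group of units of augmentation $1$. For a normal subgroup $N$, we write $I(N)$ for the ideal generated by all $n-1$, $n\in N$, in whichever group ring is under discussion. If $N$ is finite, $\widehat N$ is the sum of its elements. The torsion subgroup of a locally nilpotent group $A$ is $tA$. Multiplying each element of $H$ by its augmentation, we may and do assume that $\mathbb ZG=\mathbb ZH$ with $H\le V(\mathbb ZG)$.

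## 2. Two examples

Let $G=\langle a\rangle\times\langle x\rangle$, where $a^5=1$ and $x$ has infinite order. The element $u=a+a^{-1}-1$ is a unit of infinite order, with inverse $a^2+a^{-2}-1$. The group $H=\langle a,xu\rangle$ is a second basis of $\mathbb ZG$. Its image in $\mathbb Z[G/\langle x^{5^n}\rangle]$ is infinite for every $n$, so Weiss's theorem cannot be applied in these finite quotients. One must first separate the central factor $u$ from $x$. This is done in general in §§4–6.

Next let $P$ be a finite $p$-group and $u$ a unit of $\mathbb ZP$ which does not normalize $P$. Let $G$ be the restricted direct product of infinitely many copies of $P$, and $H$ that of the corresponding copies of $uPu^{-1}$. Again $\mathbb ZG=\mathbb ZH$. No unit of $\mathbb Z_pG$ conjugates $H$ to $G$, because a unit involves only finitely many factors. Conjugacy can thus be expected only on finitely generated subgroups.

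## 3. The second group basis

Let $G$ be locally nilpotent. Its torsion subgroup $T$ is the restricted direct product of its Sylow subgroups $T_p$. The group $\Gamma=G/T$ is orderable, so $V(\mathbb Z\Gamma)=\Gamma$. Write $\pi:\mathbb ZG\to\mathbb Z\Gamma$ for the projection. Set $G_p=G/T_{p'}$, and for $A\le G$ let $A_p$ be the image of $A$ in $G_p$.

We use some standard facts about a finitely generated nilpotent group $A$ whose torsion is a $p$-group. It is residually a finite $p$-group. Its pro-$p$ topology induces the pro-$p$ topology on each subgroup, and pro-$p$ completion is exact on such groups.

By a *level* of $A$ we mean a torsion-free normal subgroup $L$ of $p$-power index. The levels form a base of neighborhoods of $1$. For any level, $tA$ embeds in $A/L$, and
$$A=(A/L)\times_{A/(L\,tA)}(A/tA). \tag{1}$$

**Lemma A.** *Let $B$ be a finite normal $p$-subgroup of a group $A$. If a unit $u\in 1+I(B)$ of $\mathbb ZA$ has finite order $m$ prime to $p$, then $u=1$.*

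*Proof.* Since $I(B)$ is nilpotent modulo $p$, we have $u\equiv1\pmod p$. If $u=1+p^ja$ with $j\ge1$ and $a\notin p\mathbb ZA$, then $u^m\equiv1+mp^ja\not\equiv1\pmod{p^{j+1}}$. ∎

**Theorem 1.** *The group $H$ is locally nilpotent. If $S$ is its torsion subgroup, then $\pi$ induces an isomorphism $H/S\cong\Gamma$, and $I(S_{p'})=I(T_{p'})$ for every prime $p$. Thus $\mathbb ZG_p=\mathbb ZH_p$, where $H_p=H/S_{p'}$.*

*Proof.* Since $H$ spans $\mathbb ZG$, we have $\pi(H)=\Gamma$. Define $S$ to be the kernel of $\pi|_H$, so that $\ker\pi=I(S)$. For finitely generated $A\le G$, put $H_A=H\cap\mathbb ZA$ and $S_A=S\cap\mathbb ZA$. These are subgroups, and $H$ is the directed union of the $H_A$.

Let $B$ be a finite normal subgroup of $A$. The elements $h\in H_A\cap(1+I(B))$ satisfy $h\widehat B=\widehat B$. They therefore permute freely the support of $\widehat B$ in the basis $H$, preserving coefficients. So they form a finite group whose order divides the augmentation $|B|$ of $\widehat B$.

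Taking $B=tA$ shows that $S_A$ is finite. Taking $B=A\cap T_{p'}$ shows that the kernel of $S_A\to V(\mathbb ZA_p)$ is a $p'$-group, and the image is a $p$-group by Lemma A. Hence $S_A$ has a normal $p$-complement for every $p$ and is nilpotent. Moreover, $S$ is the set of torsion elements of $H$, and $I(S_{p'})\subseteq I(T_{p'})$.

Conversely, an element $t\in T_{p'}$ lies in $\mathbb ZH_A$ for some $A$, and there it lies in $1+I(S_A)$. By Lemma A its image in $\mathbb Z[H_A/(S_A\cap S_{p'})]$ is $1$. This gives the opposite inclusion.

The image of $H_A$ in $H_p$ now embeds in $V(\mathbb F_pA_p)$, which is residually a finite $p$-group. That image therefore has a normal subgroup of $p$-power index meeting the image of $S_A$ trivially. So it embeds in the product of $\pi(A)$ with a finite $p$-group, and is nilpotent. Finally, $H_A$ embeds in the product of $\pi(A)$ with finitely many of these images. ∎

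The roles of $G$ and $H$ are now symmetric. A homomorphism $\theta$ from a subgroup of $H$ to $G$ will be said to be *over $\Gamma$* if $\pi\theta=\pi$.

## 4. Rigidity modulo the center

Fix a prime $p$. Let $F$ be an algebraic closure of $\mathbb F_p$, and let $\mathcal O$ be its ring of Witt vectors. We need Weiss's theorem in the following form [W; MSZ, Theorem 1.2]:

> Let $Y$ be a finite $p$-group, $N$ a normal subgroup, and $E$ an $\mathcal OY$-lattice of finite rank. If $E$ is free over $\mathcal ON$ and $E^N$ is a permutation $\mathcal OY$-lattice, then $E$ is a permutation $\mathcal OY$-lattice.

In this section $P$ is a finite $p$-group. An element of $\mathcal OP$ or $FP$ is then a unit exactly when its augmentation is a unit.

Recall how the conjugacy theorem follows. If $Q\le V(\mathcal OP)$ is a finite $p$-group, regard $\mathcal OP$ as a lattice for $Q\times P$, acting on the left and right, and take $N=1\times P$. A permutation basis has the form $vP$ with $v$ a unit, and then $v^{-1}Qv\le P$.

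Given $N\trianglelefteq P$, call an element of the group ring *$N$-homogeneous* if its support lies in one coset of $N$. Every element $u$ is the sum of its homogeneous components $u_C$, $C\in P/N$. The next lemma is a form of Coleman's argument [C].

**Lemma B.** *Let $R$ be $\mathcal O$ or $F$. Let $a,b$ be homomorphisms from a group $Q$ to the group of $N$-homogeneous elements of $V(RP)$. If a unit $u$ satisfies $a(q)u=ub(q)$ for all $q\in Q$, then some component $u_C$ is a unit and satisfies the same equations.*

*Proof.* The group $Q$ acts on $P/N$, through a finite $p$-group, by $q\cdot C=\overline{a(q)}\,C\,\overline{b(q)}^{-1}$. We have $a(q)u_C=u_{q\cdot C}\,b(q)$, so the augmentation of $u_C$ is constant on orbits. The sum of these augmentations is a unit. Hence some fixed coset $C$ has $u_C$ of unit augmentation. ∎

For $N=1$ the lemma produces a group element in the support of $u$ which intertwines $a$ and $b$.

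**Theorem 2.** *Let $N\trianglelefteq P$, and let $K\le V(\mathcal OP)$ normalize $N$. Suppose that*
$$K_0=K\cap Z(\mathcal OP)\cap\mathcal ON$$
*has finite $p$-power index in $K$. Then $K$ is conjugate in $\mathcal OP$ to a group of $N$-homogeneous units.*

*Proof.* Let $X=K\times P$ act on $M=\mathcal OP$ by $(x,g)m=xmg^{-1}$, and similarly on $\overline M=\mathcal O[P/N]$. The group $K_0$ maps to $1$ in $\mathcal O[P/N]$, so the image of $K$ there is a finite $p$-group. As recalled above, $\overline M$ therefore has an $X$-stable basis $\Sigma$ on which $P/N$ acts regularly. Let $\Delta$ be the stabilizer in $X$ of a point of $\Sigma$. It contains $K_0\times N$, projects onto $K$, meets $P$ in $N$, and has index $|P:N|$.

Consider the ring $E$ of endomorphisms of $M$ as a right $\mathcal ON$-module, with $X$ acting by conjugation. The subgroup $1\times N$ acts trivially. So does $K_0\times1$, since left multiplication by an element of $K_0$ is right multiplication by an element of $\mathcal ON$. Thus the action is through the finite $p$-group $\overline X=K/K_0\times P/N$.

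Let $N$ act on $E$ in a second way, by $(nf)(m)=nf(m)$. Since $K$ normalizes $N$, the two actions make $E$ a lattice for $Y=N\rtimes\overline X$. Here $K/K_0$ acts on $N$ by conjugation and $P/N$ acts trivially.

As a module for this copy of $N$, $E$ is a sum of copies of $M$, so it is free. Its fixed points are
$$E^N=\operatorname{Hom}_{\mathcal ON}(M,\widehat NM)\cong\operatorname{End}_{\mathcal O}(\overline M)\cong\mathcal O[\Sigma\times\Sigma].$$
By Weiss's theorem $E$ has a $Y$-stable basis $\Omega$, and then $E^N\cong\mathcal O[N\backslash\Omega]$. A permutation lattice for a finite $p$-group determines the underlying set, so $N\backslash\Omega\cong\Sigma\times\Sigma$ as $\overline X$-sets. Consequently the stabilizer in $X$ of each point of $\Omega$ lies in a conjugate of $\Delta$.

Every $X$-fixed element of $E$ is therefore a relative trace from $\Delta$. Apply this to the identity map. Higman's criterion and the Krull–Schmidt theorem show that the indecomposable lattice $M$ is a summand of $\operatorname{Ind}_\Delta^XM_0$, for some indecomposable $\mathcal O\Delta$-lattice $M_0$ of finite rank.

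This induced lattice is indecomposable by Green's theorem [Gr]. The usual proof applies although $X$ may be infinite. Indeed, $\Delta$ is joined to $X$ by a chain of normal inclusions of index $p$. At each step the endomorphism ring of the induced lattice is graded by a group of order $p$. Modulo its graded radical it is either $F$ or a twisted group algebra of that group over $F$, so it is local.

We may therefore write $M=\bigoplus_{gN\in P/N}M_0g$, with $M_0$ stable under $\Delta$. As a right $\mathcal ON$-module, $M_0$ is projective of $\mathcal O$-rank $|N|$. Hence $M_0=v\,\mathcal ON$, and $v$ is a unit because it generates $M$. For $x\in K$ choose $(x,g)\in\Delta$. Then $xvg^{-1}\in v\,\mathcal ON$, that is, $v^{-1}xv\in\mathcal ON\,g$. ∎

## 5. A retraction for central units

Let $Z$ be a finite abelian $p$-group and $I$ the augmentation ideal of $\mathcal OZ$. We need a retraction of $V(FZ)$ onto $Z$ which respects automorphisms and inclusions.

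Let $\sigma$ be the Frobenius automorphism of $\mathcal O$, and set $\Phi(\sum a_zz)=\sum\sigma(a_z)z^p$. For $u\in1+I$ we have $u^p/\Phi(u)\in1+pI$. The integral logarithm (cf. [O])
$$\Lambda(u)=\frac1p\log\frac{u^p}{\Phi(u)}$$
is therefore a homomorphism from $1+I$ to the additive group $I$. This holds also for $p=2$.

Define additive maps $\omega,\eta:\mathcal OZ\to\mathcal O\otimes_{\mathbb Z_p}Z$ by
$$\omega(az)=a\otimes z,\qquad \eta(az)=\sum_{i=0}^{e-1}\sigma^i(a)\otimes z,\quad\text{where } z\text{ has order }p^e.$$
The map $\omega$ vanishes on $\mathcal O+I^2$, so it is a homomorphism on $1+I$. If $z\neq1$ then $z^p$ has order $p^{e-1}$, and the sums defining $\eta(paz)$ and $\eta(\Phi(az))$ differ only in the term $pa\otimes z$. Thus
$$\eta\circ(p-\Phi)=p\,\omega .$$

Now let $u=1+px$ with $x\in I$. Then $\log u=py$ with $y\equiv x\pmod{I^2}$, and $\Lambda(u)=py-\Phi(y)$. It follows that $\eta\Lambda(u)=p\omega(y)=p\omega(x)=\omega(u)$. So the homomorphism $\omega-\eta\Lambda$ factors through $(1+I)/(1+pI)=V(FZ)$. It sends $z\in Z$ to $1\otimes z$, since $\Lambda(z)=0$.

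Finally, $\mathbb Z_p$ is complete and pure in $\mathcal O$, so there is a $\mathbb Z_p$-linear map $\tau:\mathcal O\to\mathbb Z_p$ with $\tau(1)=1$. Fix one, and put $r_Z=(\tau\otimes1)\circ(\omega-\eta\Lambda)$. As injective homomorphisms preserve orders of elements, we have proved the following.

**Theorem 3.** *There are homomorphisms $r_Z:V(FZ)\to Z$, one for each finite abelian $p$-group $Z$, which restrict to the identity on $Z$ and are natural with respect to injective homomorphisms.* ∎

From here through §7 assume that $T$, and hence $S$, is a $p$-group.

Let $N$ be a finite normal subgroup of $G$ and put $Z=C_N(T)$. Deleting the terms outside $Z$ is a ring homomorphism $(FN)^T\to FZ$, the Brauer homomorphism, and it preserves augmentation. Following it by $r_Z$ gives a $G$-equivariant retraction
$$\rho:V(FN)^T\to Z.$$
Set $U(N)=V(\mathcal ON)^T$, and let $U_0(N)$ be the kernel of reduction modulo $p$ followed by $\rho$. The group $U_0(N)$ depends only on $N$ and the image of $T$ in $\operatorname{Aut}N$. Also $U_0(N)\le U_0(N_1)$ whenever $N\le N_1$.

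If $A\le G$ is finitely generated and contains $N$, and $P=A/L$ for a level $L$, then
$$P\cdot U(N)=P\ltimes U_0(N),\qquad P\cdot V(FN)^T=P\ltimes\ker\rho. \tag{2}$$

## 6. Finite normal subgroups and central factors

The first assertion of the next lemma is the classical correspondence of finite normal subgroups. We include a proof because the same argument gives the second.

**Lemma C.** *For each finite normal subgroup $N$ of $G$ there is a finite normal subgroup $N'$ of $H$ with $\widehat{N'}=\widehat N$. Thus $|N'|=|N|$ and $I(N')=I(N)$. Moreover,*
$$|S:C_S(N')|=|T:C_T(N)|.$$

*Proof.* Choose a finitely generated $B\le H$ with $N\subset\mathbb ZB$. Choose a level $L$ of $B$ such that the union of the supports of the elements of $N$ injects into $B/L$. Then $N$ embeds in $V(\mathcal O[B/L])$ and is conjugate there to a subgroup of $B/L$. Being central, $\widehat N$ is unchanged by this conjugation. So $\widehat N$ is the sum of a set $N'$ of $|N|$ elements of $H$.

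The equation $\widehat N^2=|N|\widehat N$ shows that $N'$ is a subgroup, and centrality shows that it is normal. Both $I(N)$ and $I(N')$ are the annihilator of $\widehat N$.

Now take a finite subgroup $S_1\ge N'$ with $S=S_1C_S(N')$. Embed it in $V(\mathcal O[A/L])$, for a suitable finitely generated $A\le G$ containing $N$ and a suitable level $L$, and conjugate it into $A/L$. Since $S_1\subset1+I(tA)$ and $N'\subset1+I(N)$, the conjugate of $S_1$ lies in $tA$ and that of $N'$ is $N$. This gives $|S:C_S(N')|\le|T:C_T(N)|$. The reverse inequality follows by symmetry. ∎

We next locate the central factor of an element of $H$. Let $*$ be the usual conjugate-linear involution of $\mathbb CG$.

**Theorem 4.** *For each $x\in H$ there is a self-adjoint central element $\ell(x)$ of $\mathbb CG$ with the following property. If $A\le G$ is finitely generated and $x\in\mathbb ZA$, then $\ell(x)\in\mathbb C[tA]$, and for each level $L$ of $A$ there is an $m>0$ such that*
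$$x^m=\exp(m\,\ell(x))\quad\text{in }\mathbb C[A/L].$$
*In particular, the support of $\ell(x)$ generates a finite normal subgroup of $G$, and $\ell(x)=0$ if $x$ has finite order.*

*Proof.* Fix $A$ and $L$. We first show that a power of $x$ is central in $\mathbb Z[A/L]$. Choose finitely generated groups $B\le H$ and $A_1\le G$ with $\mathbb ZA\subseteq\mathbb ZB\subseteq\mathbb ZA_1$, and a level $L_1$ of $A_1$ with $L_1\cap A\le L$. Let $\mathcal A\subseteq\mathcal B$ be the images of $\mathbb CA$ and $\mathbb CB$ in $\mathbb C[A_1/L_1]$.

An irreducible nilpotent linear group has center of finite index (cf. [We]). So a power of $x\in B$ is central in $\mathcal B/\operatorname{rad}\mathcal B$. But $\mathcal A$ is semisimple, so it meets $\operatorname{rad}\mathcal B$ trivially. The same power is therefore central in $\mathcal A$, and hence in its quotient $\mathbb C[A/L]$.

Next we compute $|\det_Wx|$ for the finite-dimensional unitary representations $W$ of $A$. Let $e_1,\dots,e_s$ be the sums over the $A$-orbits of the primitive central idempotents of $\mathbb C[tA]$. Choose a minimal self-adjoint idempotent $f_i\in e_i\mathbb C[tA]$. Then $\mathbb CA$ is Morita equivalent to the product of the rings $R_i=f_i\mathbb CAf_i$.

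Each $R_i$ is graded by $A/tA$. Its component in degree $\gamma$ is one-dimensional if $\gamma$ fixes the character belonging to $f_i$, and is zero otherwise. We may choose the spanning elements $u_\gamma$ so that $u_\gamma^*u_\gamma=u_\gamma u_\gamma^*=f_i$. Thus $R_i$ is a twisted group algebra of a poly-infinite-cyclic group, and so an iterated skew Laurent extension of $\mathbb C$.

For a regular noetherian ring $R$ with an automorphism $\alpha$, the results of [FH] say that $K_0(R)\to K_0(R_\alpha[t^{\pm1}])$ is onto and that there is an exact sequence
$$K_1(R)\to K_1(R_\alpha[t^{\pm1}])\to K_0(R)$$
in which $[t]\mapsto\pm[R]$. By induction, $K_0(R_i)$ is generated by the free module, and $K_1(R_i)$ is generated by the scalars and the $u_\gamma$. Hence the class of $x$ in $K_1(\mathbb CA)$ is a product of classes of units $1-f_i+\lambda u_\gamma$, with $\lambda\in\mathbb C^\times$.

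The determinant of such a unit on $W$ has absolute value $|\lambda|^{\dim f_iW}$, and $\dim f_iW$ is a fixed multiple of $\dim e_iW$. There is therefore a real linear combination $\ell_A$ of the $e_i$ such that
$$\log|\det\nolimits_Wx|=\operatorname{tr}_W\ell_A\quad\text{for all }W.$$

Let $c$ be the image of $x^n$ in $\mathbb Z[A/L]$, with $n>0$ chosen to make it central. Evaluating on the irreducible representations of $A/L$ gives $cc^*=\exp(2n\ell_A)$. The central unit $d=c^{-1}c^*$ has integer coefficients and satisfies $dd^*=1$. So it is, up to sign, a group element, and has finite order $j$. Then $x^m=\exp(m\ell_A)$ in $\mathbb C[A/L]$ for $m=2nj$.

Finally, let $A\le A_2$ be finitely generated. Take a level $L_2$ of $A_2$ and the level $L_2\cap A$ of $A$. For a suitable $m$ we obtain $\exp(m\ell_A)=\exp(m\ell_{A_2})$ in $\mathbb C[tA_2]$. Both exponents are self-adjoint, so $\ell_A=\ell_{A_2}$. This common element is $\ell(x)$. It commutes with every such $A_2$, and so is central in $\mathbb CG$. ∎

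## 7. Local solutions

Let $K\le H$ be finitely generated. A finite normal subgroup $N$ of $G$ will be called a *frame* for $K$ if
$$N'\le K\quad\text{and}\quad S=tK\cdot C_S(N').$$
For finitely generated $A\le G$, let $\mathfrak m_A$ be the ideal of $\mathcal OA$ generated by $p$ and the augmentation ideal. For any level $L$, the images of its powers tend to zero in $\mathcal O[A/L]$. Conversely, each power $\mathfrak m_A^n$ contains $I(L)$ for all sufficiently small levels $L$.

An injective homomorphism $\theta:K\to G$ is a *chart with frame $N$* if $N$ is a frame for $K$ and the following holds. There is a finitely generated $A\le G$, containing $N$ and $\theta(K)$ and with $K\subset\mathbb ZA$, such that for every $n$ one can find

- an element $v\in\mathcal OA$ of augmentation $1$, and
- a function $w:K\to U_0(N)$ equal to $1$ on $tK$,

for which
$$xv\equiv v\,\theta(x)\,w(x)\pmod{\mathfrak m_A^n}\qquad\text{for all }x\in K. \tag{3}$$

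Here $v$ and $w$ may depend on $n$, and $A$ may always be enlarged. Three properties are immediate from the definition. A $G$-conjugate of a chart is a chart. The frame may be replaced by any larger frame for $K$. A chart restricts to a chart on any subgroup for which $N$ is still a frame.

**Lemma D.** *Let $\theta$ be a chart on $K$ with frame $N$. Then:*

i) *$\theta(N')=N$ and $T=\theta(tK)\,C_T(N)$;*

ii) *with the roles of $G$ and $H$ exchanged, $\theta^{-1}$ is a chart on $\theta(K)$ with frame $N'$;*

iii) *$\ell(x)\in\mathbb CN$ for all $x\in K$.*

*Proof.* i) For $s\in N'$, read (3) in $F[A/NL]$, where $L$ is a level and $n$ is large. It gives $\theta(s)\in NL$. As $\theta(s)$ has finite order, it lies in $N$. Both assertions now follow from the equalities of orders and indices in Lemma C.

ii) By i), the linear extension of $\theta^{-1}$ carries $U_0(N)$ onto $U_0(N')$. Let $v'=\sum_{i<n}(1-v)^i$, an inverse of $v$ modulo $\mathfrak m_A^n$. Since $w=1$ on $N'$, we have $av'\equiv v'\theta^{-1}(a)$ for all $a\in\mathcal ON$. So (3) can be rewritten as
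$$\theta(x)\,v'\equiv v'\,x\,\theta^{-1}(w(x))^{-1}.$$
It remains only to choose a finitely generated $B\le H$ with $A\subset\mathbb ZB$, for then $\mathfrak m_A\subseteq\mathfrak m_B$.

iii) Fix a level $L$. Choose $m$ as in Theorem 4, and such that $\theta(x)^m\in L$. Apply (3) to $x^m$. Since $x^m$ is central in $\mathcal O[A/L]$, it is congruent there to $w(x^m)\in\mathcal ON$ modulo the image of $\mathfrak m_A^n$. This holds for every $n$, so $\exp(m\ell(x))$ is supported on $N$. So is $\ell(x)$, which is a polynomial in it. ∎

The necessary condition iii) is also sufficient.

**Theorem 5.** *Let $N$ be a frame for $K$, and suppose that $K$ is generated by elements $x$ with $\ell(x)\in\mathbb CN$. Then $K$ has a chart over $\Gamma$ with frame $N$.*

*Proof.* Choose a finitely generated $A\ge N$ with $K\subset\mathbb ZA$. Let $L$ be any level so small that $tK$ embeds in $V(\mathbb ZP)$, where $P=A/L$. Let $\widetilde K$ be the image of $K$ in $V(\mathbb ZP)$.

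By Theorem 4, each of the given generators has a power in $\widetilde K_0=\widetilde K\cap Z(\mathcal OP)\cap\mathcal ON$. The finitely generated nilpotent group $\widetilde K/\widetilde K_0$ is therefore finite. It is a $p$-group, because it embeds in the quotient of the pro-$p$ group $V(\mathbb Z_pP)$ by a closed central subgroup.

We now conjugate $\widetilde K$ three times.

1. Conjugate $tK$ into $P$. As in Lemma C, this carries $N'$ onto $N$, so $\widetilde K$ now normalizes $N$.
2. By Theorem 2, conjugate so that all elements of $\widetilde K$ become $N$-homogeneous.
3. The finite group $tK$ is still conjugate to a subgroup of $P$, and by Lemma B the conjugating unit may be taken to be $N$-homogeneous. Conjugate by that unit.

After these steps $\widetilde K$ is homogeneous and $tK$ is a subgroup of $tA\le P$, with $N'$ corresponding to $N$. By Lemma C, this subgroup has the same image in $\operatorname{Aut}N$ as $T$.

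Each $x\in\widetilde K$ normalizes $tK$. By Lemma B, applied with the trivial normal subgroup, some $g$ in the support of $x$ acts on $tK$ as $x$ does. Then $g^{-1}x$ lies in $\mathcal ON$ and centralizes $tK$, so it lies in $U(N)$. By (2) we obtain a unit $v\in V(\mathcal OP)$, a homomorphism $\theta_L:K\to P$ injective on $tK$, and a function $w:K\to U_0(N)$ trivial on $tK$, such that
$$xv=v\,\theta_L(x)\,w(x)\quad\text{in }\mathcal OP.$$

Project this equation to $\mathcal O[P/tA]$. There $w$ disappears, and $x$ becomes the group element given by $\pi(x)$. By Lemma B the two resulting homomorphisms $K\to P/tA$ are conjugate in $P/tA$. After multiplying $v$ by an element of $P$ we may suppose that they are equal. By (1), $\theta_L$ then lifts to a homomorphism $K\to A$ over $\Gamma$. This lift is injective, since its kernel lies in $tK$.

There are only finitely many homomorphisms $K\to A$ over $\Gamma$. One of them therefore occurs for arbitrarily small levels, and it is a chart. ∎

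**Theorem 6.** *Let $K\le K_1\le H$ be finitely generated. Let $\theta$ and $\theta_1$ be charts over $\Gamma$ on $K$ and $K_1$, with frames $N\le N_1$. Then $\theta_1|_K$ is conjugate to $\theta$ by an element of $G$.*

*Proof.* Suppose first that $K=K_1$ and $N=N_1$. Take a group $A$ serving for both charts, a level $L$, and $P=A/L$. By (3) there is a unit $u\in FP$ with
$$\theta(x)w(x)\,u=u\,\theta_1(x)w_1(x)\qquad(x\in K).$$
Both $x\mapsto\theta(x)w(x)$ and $x\mapsto\theta_1(x)w_1(x)$ are homomorphisms into $V(FP)$. So by Lemma B we may assume that $u$ is $N$-homogeneous of augmentation $1$.

Apply Lemma B again, now to $tK$ and the trivial normal subgroup. It gives an element $g$ in the support of $u$ with $\theta(s)g=g\theta_1(s)$ for all $s\in tK$. Then $ug^{-1}\in FN$ centralizes $\theta(tK)$, and hence $T$, by Lemma D. The displayed equation therefore takes place in $P\cdot V(FN)^T$. Projecting to $P$ by (2) shows that $\theta$ and $\theta_1$ are conjugate modulo $L$. By compactness they are conjugate by an element $\hat g$ of the pro-$p$ completion of $A$.

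The image of $\hat g$ in the completion of $\pi(A)$ centralizes $\pi(K)$. We claim that it lies in the closure of the centralizer of $\pi(K)$ in $\pi(A)$. Let $1=Z_0\le Z_1\le\cdots$ be the upper central series of $\pi(A)$, and let $a_1,\dots,a_d$ generate $\pi(K)$. Put
$$C_i=\{\gamma\in\pi(A):[\gamma,a_j]\in Z_i\text{ for all }j\}.$$
Then $C_i=\pi(A)$ for large $i$, and $C_{i-1}$ is the kernel of the homomorphism
$$C_i\to(Z_i/Z_{i-1})^d,\qquad\gamma\mapsto([\gamma,a_j])_j.$$
By exactness of completion and descending induction, the image of $\hat g$ lies in the closure of every $C_i$. The case $i=0$ is the claim.

We can therefore find $g\in A$ which is congruent to $\hat g$ modulo a level and for which $\pi(g)$ centralizes $\pi(K)$. This element conjugates one chart to the other both modulo that level and modulo $tA$. By (1) it does so in $A$.

In the general case put $K^+=K\cdot tK_1$. Both $N$ and $N_1$ are frames for $K^+$. This group is generated by $K$ and elements of finite order. So by Lemma D iii) and Theorem 5 it has a chart $\theta^+$ over $\Gamma$ with frame $N$. The case already proved, applied to $K^+$ and $N_1$, shows that $\theta^+$ is conjugate to $\theta_1|_{K^+}$. Applied to $K$ and $N$, it shows that $\theta^+|_K$ is conjugate to $\theta$. ∎

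## 8. The global solution

Now let $G$ again be an arbitrary locally nilpotent group. By Theorem 1, the results of §§5–7 apply to $\mathbb ZG_p=\mathbb ZH_p$ for each prime $p$.

A homomorphism $\theta$ from a finitely generated $K\le H$ to $G$ induces homomorphisms $\theta_p:K_p\to G_p$, where $K_p$ is the image of $K$ in $H_p$. Call $\theta$ *admissible* if

- it is injective,
- $\pi\theta$ is conjugate to $\pi|_K$ by an element of $\Gamma$, and
- every $\theta_p$ is a chart.

The map on the trivial subgroup is admissible, with all frames trivial. A $G$-conjugate of an admissible map is admissible. By Lemma D so is its inverse, with the roles of $G$ and $H$ exchanged.

**Lemma E.** *Let $\theta:K\to G$ be admissible and $h\in H$. Then $\theta$ extends to an admissible map whose domain contains $h$.*

*Proof.* After conjugating we may assume that $\theta$ is over $\Gamma$. Choose a finitely generated $A\le G$ containing $\theta(K)$, with $\langle K,h\rangle\subset\mathbb ZA$. Let $\Pi$ be the set of primes dividing $|tA|$.

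For $p\in\Pi$ choose a finite normal subgroup $N^{(p)}$ of $G_p$ which contains a frame of the chart $\theta_p$. Choose it also to contain the supports of the elements $\ell(x)$, for $x$ in a finite generating set of $\langle K,h\rangle_p$. Adjoin to $\langle K,h\rangle$ finitely many elements of the Sylow subgroups $S_p$, $p\in\Pi$, to obtain a group $J$ such that $N^{(p)}$ is a frame for $J_p$ for each $p\in\Pi$.

By Theorem 5 there is a chart $\psi_p:J_p\to G_p$ over $\Gamma$ with frame $N^{(p)}$. By Theorem 6 there is an element $g_p\in G$ with
$$g_p^{-1}\psi_p(x)g_p=\theta_p(x)\qquad(x\in K_p).$$
Since both maps are over $\Gamma$, the element $\pi(g_p)$ centralizes $\pi(K)$.

For $p\notin\Pi$ the group $A_p$ is torsion-free, and $J_p=\langle K,h\rangle_p\le V(\mathbb ZA_p)=A_p$. Let $\psi_p$ be this inclusion, which is a chart with trivial frame. It extends $\theta_p$, since $\pi$ is injective on $A_p$. Put $g_p=1$.

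The maps $\psi_p$ fit together. Given $x\in J$, choose $a\in A$ with $\pi(a)=\pi(x)$. Then $\psi_p(x)$ is the image of $t_pa$ for some $t_p\in T_p$, with $t_p=1$ for $p\notin\Pi$. Set $\psi(x)=(\prod_pt_p)\,a$. Since $G$ embeds in $\prod_pG_p$ and $H$ embeds in $\prod_pH_p$, this defines an injective homomorphism $\psi:J\to G$ inducing all the $\psi_p$. It is admissible.

It remains to replace the $g_p$ by a single element. Let $B$ be generated by $A$, $\psi(J)$ and the $g_p$. Let $D$ be the subgroup of those $g\in B$ for which $\pi(g)$ centralizes $\pi(K)$. For each prime $p$ dividing $|tB|$ choose a level $L_p$ of $B_p$.

The images of $D$ in the groups $B_p/L_p$ have coprime orders. So some $g\in D$ has the same image as $g_p$ in each of them. By (1), the maps $g^{-1}\psi g|_K$ and $\theta$ agree in $B_p$ for these primes. They agree in $B_p$ for all other primes as well, since there $\pi$ is injective on $B_p$. Hence $g^{-1}\psi g$ extends $\theta$. ∎

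By symmetry an admissible map can also be extended so that its image contains any given element of $G$. If $G$ is countable then so are $\mathbb ZG$ and $H$. Enumerate both groups and apply the two kinds of extension alternately, beginning with the trivial map. The union of the resulting chain is an isomorphism. We have reached our main result.

**Theorem 7.** *Let $G$ be a locally nilpotent group and $H$ any group with $\mathbb ZG\cong\mathbb ZH$. Then there is a nonempty family of isomorphisms between finitely generated subgroups of $H$ and of $G$ which has the back-and-forth property. If $G$ is countable, then $G\cong H$.* ∎

**Corollary.** *The integral group ring of a locally nilpotent group of any cardinality determines the isomorphism types of its finitely generated subgroups, its laws, and its first-order theory.* ∎

In particular, the isomorphism theorem of Roggenkamp and Scott holds for all countable locally finite $p$-groups and for all countable nilpotent groups.

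Countability entered only in the last step, and we have not been able to remove it. For uncountable groups an isomorphism obtained in this way would require a coherent choice from an uncountable inverse system of conjugacy classes of embeddings, and surjective systems of that size can have empty limit. Whether this occurs for two bases of one integral group ring remains open.
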